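\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}_n}
\newcommand{\Sn}{\mathcal{S}_n^0}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\begin{center}
{\Large\bf The order of growth in the Bieberbach problem\\[2mm]
for the Loewner equation in higher dimensions}\\[4mm]
Claude. Autonomous unpublished manuscript
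\end{center}

\renewcommand{\thefootnote}{}
\footnotetext{Mathematics Subject Classification \quad Primary 32H02 $\cdot$ 30C50 $\cdot$ 30C55}

\begin{abstract}
\noindent We study the largest possible modulus $A_n(m)$ of the coefficient of $z_1^m$ in the first component of a mapping with parametric representation on the Euclidean unit ball of $\C^n$. The analogue of the Bieberbach conjecture would be $A_n(m)=m$. We show that even the order of magnitude is wrong. There is an $\eps>0$ such that, in each fixed and sufficiently large dimension, $m^{1+\eps}\le A_n(m)\le m^{2-\eps}$ for all large $m$. The upper bound holds in every dimension and lowers the exponent in the known quadratic estimate. The lower bound is obtained by steering Cantor sets of boundary points with the Loewner equation.
\end{abstract}

\section{Introduction}

Let $\B^n$ be the Euclidean unit ball of $\C^n$. The normalized univalent maps on $\B^n$ admit no coefficient bounds when $n>1$. The usual substitute for the class of schlicht functions is therefore the set of those maps which are generated by the Loewner equation.

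\begin{definition}
Let $\M$ be the set of holomorphic maps $h:\B^n\to\C^n$ with $h(0)=0$, $dh_0=-\id$ and $\Re\langle h(z),z\rangle\le0$. A \emph{Herglotz vector field} is a measurable family $G(\cdot,t)\in\M$, $t\ge0$. It determines maps $\varphi_t=\varphi^G_t:\B^n\to\B^n$ by
\[
\dot\varphi_t(z)=G(\varphi_t(z),t),\qquad \varphi_0(z)=z .
\]
We call $\varphi_T^G$ \emph{reachable in time $T$}. The class $\Sn$ of mappings with \emph{parametric representation} consists of all limits $f=\lim_{t\to\infty}e^t\varphi_t^G$.
\end{definition}

We use the following facts from \cite{GHK,GK}. The sets $\M$ and $\Sn$ are compact, $e^T\varphi_T\in\Sn$, and the growth theorem holds:
\begin{equation}\label{eq:growth}
\frac{\|\varphi_t(z)\|}{(1+\|\varphi_t(z)\|)^2}\le e^{-t}\|f(z)\|\le\frac{\|\varphi_t(z)\|}{(1-\|\varphi_t(z)\|)^2},\qquad t\ge0 .
\end{equation}
Write $f=\sum P_m$ with $P_m$ homogeneous of degree $m$, and put
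\[
A_n(m):=\max\big\{|\langle P_m(w),w\rangle| \,:\, f\in\Sn,\ \|w\|=1\big\}.
\]
By unitary invariance one may fix $w=(1,0,\dots,0)$. Adjoining coordinates on which $G$ acts as $-\id$ shows that $A_n(m)$ is nondecreasing in $n$.

In one variable, Littlewood \cite{Li} proved $A_1(m)<em$ and de Branges \cite{dB} proved $A_1(m)=m$. Also $A_n(2)=2$ for all $n$. The inequality $|\langle P_m(w),w\rangle|\le m$ is the standard candidate for a Bieberbach conjecture on the ball. It goes back to Graham, Hamada and Kohr \cite{GHK}, following Gong's conjecture for starlike maps of the polydisc \cite{Go}. Bracci and Roth \cite{BR}, who write everything for $n=2$, ask whether it holds on the whole class. Extremal problems of this kind are the object of the variational methods of Roth \cite{Ro} and of Bracci, Graham, Hamada and Kohr \cite{BGHK}, and of Bracci's shearing process \cite{Br}. For the order of growth, the only published information we know of is
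\[
m\le A_n(m)\le Cm^2 .
\]
It comes from the Koebe function on one side, and from \eqref{eq:growth} and Cauchy's estimate on the other. We prove that neither exponent is the right one in general.

\begin{theorem}[Failure of Littlewood's estimate]\label{thm:lower}
There are $\eps>0$ and integers $n_0,m_0$ such that
\[
A_n(m)\ge m^{1+\eps}\qquad\text{for all } n\ge n_0 \text{ and all } m\ge m_0 .
\]
\end{theorem}

The dimension does not grow with $m$. Hence the Bieberbach inequality on $\Sn$ cannot be saved by inserting a factor which depends on $n$.

\begin{theorem}\label{thm:upper}
There are absolute constants $\eps,C>0$ such that for every $n\ge1$, every $f\in\Sn$ and every unit vector $w$,
\[
\int_0^{2\pi}\|f(re^{i\theta}w)\|\,d\theta\le\frac{C}{(1-r)^{2-\eps}}\quad(0<r<1)
\qquad\text{and}\qquad \|P_m(w)\|\le Cm^{2-\eps}.
\]
\end{theorem}

We do not compute $n_0$ or the optimal exponents. Our method does not decide whether the growth is superlinear for $n=2$ or for starlike maps.

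As in \cite{Ro}, we regard the Loewner equation as a control system, but we control points of the sphere. Suppose that $N$ points of the circle $\{e^{i\theta}w\}$ can be kept on the sphere for a time $T$, with angular derivatives at most $\Lambda$. The relevant quantity is $Ne^T/\Lambda^2$, which equals $1$ for the Koebe flow. We first make it arbitrarily large, by spreading the points over $N$ orthogonal directions. We then bring the points back, at a cost which does not depend on $N$. An auxiliary matrix variable records where each point has been, much as in Smale's solenoid. This allows us to repeat the process indefinitely in a fixed dimension.

Sections \ref{sec:steer} and \ref{sec:thin} contain the tools for moving boundary points. The spreading is carried out in Section \ref{sec:cascade} and the return in Section \ref{sec:merge}. Theorem \ref{thm:lower} is proved in Section \ref{sec:lower}. Section \ref{sec:upper} is independent of the others and proves Theorem \ref{thm:upper}. The letters $c,C$ denote positive constants which may change from line to line.

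\section{Steering boundary points}\label{sec:steer}

For $w\in\partial\B^n$ let $H_w(z):=|1-\langle z,w\rangle|^2/(1-\|z\|^2)$. Both $1-\|z\|^2$ and $\|z-w\|^2$ are at most $2|1-\langle z,w\rangle|$, so
\begin{equation}\label{eq:horo}
\|z-w\|^2\le4H_w(z).
\end{equation}

\begin{definition}
Let $w,w'\in\partial\B^n$. A self-map $\varphi$ of $\B^n$ \emph{carries $w$ to $w'$ with dilation $\Lambda$} if $H_{w'}\circ\varphi\le\Lambda H_w$. A field $h\in\M$ has \emph{velocity $v$ and rate $\chi$ at $w$} if
\[
\lim_{r\to1-}h(rw)=v,\qquad \limsup_{r\to1-}\frac{-\Re\langle h(rw),w\rangle}{1-r}\le\chi .
\]
\end{definition}

Under composition of reachable maps, times add and dilations multiply. The next lemma is a version of Julia's inequality for generators (cf.~\cite{BCD,ERS}) with a moving boundary point.

\begin{lemma}\label{lem:julia}
Consider a family of piecewise $C^1$ paths $w:[0,T]\to\partial\B^n$ with common break points, and a piecewise continuous function $\chi$. Suppose that for all but finitely many $t$ there is an $h\in\M$ which has velocity $\dot w(t)$ and rate $\chi(t)$ at $w(t)$ for each of the paths. Then some map reachable in time $T$ carries each $w(0)$ to $w(T)$ with dilation $\exp\int_0^T\chi$.
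\end{lemma}

\begin{proof}
The quantity $|1-\langle z,z'\rangle|^2/((1-\|z\|^2)(1-\|z'\|^2))$ does not increase under holomorphic maps between balls \cite[Theorem 8.1.4]{Ru}. Differentiate its logarithm along the flow of $h$, take $z'=rw(t)$ and let $r\to1$. This gives
\begin{equation}\label{eq:julia}
\frac{2\Re\langle h(z),z\rangle}{1-\|z\|^2}-2\Re\frac{\langle h(z),w(t)\rangle+\langle z,\dot w(t)\rangle}{1-\langle z,w(t)\rangle}\le\chi(t),\qquad z\in\B^n .
\end{equation}
Between break points, the validity of \eqref{eq:julia} for all paths is a closed condition on $(t,h)$. Since $\M$ is compact, we can select solutions $h=G(\cdot,t)$ measurably. At $z=\varphi_t^G(z_0)$ the left side of \eqref{eq:julia} is $\frac{d}{dt}\log H_{w(t)}(\varphi^G_t(z_0))$.
\end{proof}

\begin{definition}
A \emph{motion} of duration $T$ consists of finitely many piecewise $C^1$ paths $w_j$, defined on $[0,T]$, in the unit sphere of a Hilbert space, with $w_j(t)\ne w_k(t)$ for $j\neq k$. Its \emph{Pick matrix} for a piecewise continuous rate $\chi(t)$ is
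\begin{align*}
\Pi_{jk}&:=\frac{d}{dt}\log\big(1-\langle w_j,w_k\rangle\big)-\frac12\langle w_j-\dot w_j,w_k-\dot w_k\rangle\qquad(j\neq k),\\
\Pi_{jj}&:=\chi-\frac12\|w_j-\dot w_j\|^2 .
\end{align*}
The motion is \emph{admissible with dilation} $\exp\int_0^T\chi$ if $\Pi(t)$ is positive definite for all $t$, including the one-sided values at break points.
\end{definition}

Let $M_d$ be the space of complex $d\times d$ matrices with the Hilbert--Schmidt norm. For $n=ld^2$ we identify $\C^n$ with $\C^l\otimes M_d$ and write $z=\sum e_i\otimes Z_i$, where $e_0,e_1,\dots$ is the standard basis.

\begin{theorem}\label{thm:pick}
Let $(w_j)$ be an admissible motion in $\C^l$ with duration $T$ and dilation $\Lambda$, and let $n=ld^2$. Then some self-map of $\B^n$ reachable in time $T$ carries $w_j(0)\otimes uu^{\top}$ to $w_j(T)\otimes uu^{\top}$ with dilation $\Lambda$, for all $j$ and all unit vectors $u\in\R^d$.
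\end{theorem}

\begin{proof}
We use the lurking isometry argument of Pick interpolation \cite{AM} and evaluate the resulting formula at matrices. Fix $t$, put $v_j=\dot w_j$, and let $N$ be the number of points. Choose linearly independent $g_j\in\C^N$ with $\langle g_j,g_k\rangle=2\Pi_{jk}$. Put $f_j=(w_j-v_j,g_j)\in\mathcal K:=\C^l\oplus\C^N$. Then $\|f_j\|^2=2\chi$, and for all $j,k$
\[
\langle f_j,f_k\rangle(1-\langle w_j,w_k\rangle)=\langle w_j-v_j,w_k-v_k\rangle-\langle w_j+v_j,w_k+v_k\rangle .
\]
This says that $f_j\otimes w_j\mapsto(w_j+v_j,g_j)$ preserves inner products. Extend this map linearly, and by zero on the orthogonal complement, to a partial isometry $V:\mathcal K\otimes\C^l\to\mathcal K$. For $z=\sum e_i\otimes Z_i$ define an operator on $\mathcal K\otimes M_d$ by
\[
V_z(f\otimes Y)=\sum_iV(f\otimes e_i)\otimes Z_iY .
\]
Its norm is at most $\|z\|$. Let $J=\operatorname{diag}(\id,-\id)$ on $\C^l\oplus\C^N$ and define $h$ by
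\[
(z-h(z),g(z))=f(z):=2(J\otimes\id+V_z)^{-1}(z,0).
\]
Then $h(z)=-z+O(\|z\|^2)$ and $V_zf(z)=(z+h(z),g(z))$. Therefore
\begin{equation}\label{eq:diss}
-4\Re\langle h(z),z\rangle=\|f(z)\|^2-\|V_zf(z)\|^2\ge0,
\end{equation}
and $h\in\M$.

Fix $j$ and let $Wf=V(f\otimes w_j)$. We claim that $J+W$ is invertible. If $W\xi=-J\xi$, then $V$ preserves the norm of $\xi\otimes w_j$, so $\xi\otimes w_j=\sum c_kf_k\otimes w_k$. Hence
\[
\xi=\sum c_k\langle w_k,w_j\rangle f_k,\qquad W\xi=\sum c_k(w_k+v_k,g_k).
\]
The second component of $W\xi=-J\xi$ gives $c_k(1-\langle w_k,w_j\rangle)=0$, so $c_k=0$ for $k\neq j$. The first component then gives $c_j=0$. This proves the claim.

At $z=rw_j\otimes uu^\top$ we have $f(z)=f^r\otimes uu^\top$, where
\[
f^r=2r(J+rW)^{-1}(w_j,0)=f_j+O(1-r).
\]
So $h$ has velocity $v_j\otimes uu^\top$. The nonnegative Hermitian form $\|f\|^2-\|Wf\|^2$ vanishes at $f_j$ and is therefore $O((1-r)^2)$ at $f^r$. Thus \eqref{eq:diss} equals $2\chi(1-r^2)+O((1-r)^2)$, and $h$ has rate $\chi$. Now apply Lemma \ref{lem:julia}.
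\end{proof}

\section{Motions of thin sets}\label{sec:thin}

We next replace each point of an admissible motion by a small cluster. It is essential that no constant depends on the number of points in the cluster.

\begin{definition}
Let $0<\beta<1$. A nonempty finite set $E\subset\R$ is \emph{$(A,\beta)$-thin} if for every $\delta\in(0,1]$ it can be covered by at most $A\delta^{-\beta}$ closed intervals of length $\delta$.
\end{definition}

\begin{remark}\label{rem:thin}
Thinness is preserved by $1$-Lipschitz maps. If $E\subset[-1,1]$ is $(N,\frac12)$-thin, then its image under a $(2N^2)^{-1}$-Lipschitz map is $(1,\frac12)$-thin. Indeed, one interval suffices for $\delta\ge N^{-2}$, and for smaller $\delta$ we cover $E$ by intervals of length $N^2\delta$.
\end{remark}

For a finite set $E$ put $d(\xi)=\min\{1,\dist(\xi,E)\}$ and $x_0=\min E$. For $x,y\in E$ define
\[
S_E(x,y)=\int_\R\frac{d(\xi)^2\,d\xi}{(\xi-x)(\xi-y)},\qquad v_E(x)=(x-x_0)S_E(x,x_0).
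\]
These quantities depend continuously on the points of $E$, and
\begin{equation}\label{eq:S}
v_E(x)-v_E(y)=(x-y)S_E(x,y),\qquad |S_E|\le4 .
\end{equation}
For $c\in\C^E$ let $\|c\|_E^2=\sum c_x\overline{c_y}S_E(x,y)$. The following lemma is a dual form of the principle that smooth functions on thin sets can be interpolated by holomorphic ones, cf.~\cite{ATW,Dy}.

\begin{lemma}\label{lem:dom}
There are $R=R(\beta)$ and $C=C(A,\beta)$ such that for every $(A,\beta)$-thin $E\subset[-3,3]$, every $K\in C^R([-4,4]^2)$ and all $a,b\in\{0,1\}$,
\[
\Big|\sum_{x,y\in E}c_x\overline{c'_y}\,v_E(x)^av_E(y)^bK(x,y)\Big|\le C\|K\|_{C^R}\|c\|_E\|c'\|_E .
\]
\end{lemma}

\begin{proof}
Let $U_a(z)=\sum c_xv_E(x)^a/(z-x)$, so that $\|c\|_E=\|d\,U_0\|_{L^2(\R)}$. Let $F$ be the outer function in the upper half-plane with $|F|=d$ on $\R$. Since $|F(z)|\le\min\{1,|z-x|\}$ for $x\in E$, we have $FU_0\in H^2$. Hence $|FU_0(z)|\le\|c\|_E(\Im z)^{-1/2}$.

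With $\eta=(1-\beta)/2$, thinness gives $\int_{\{d<1\}}d^{-\eta}\le C$. By Jensen's inequality, $|F(z)|^{-\eta}\le1+C/\Im z$. The lower half-plane is treated in the same way. Moreover,
\[
U_1(z)=U_0(z)\int d(\xi)^2\Big(\frac1{\xi-z}-\frac1{\xi-x_0}\Big)d\xi-\int\frac{d(\xi)^2U_0(\xi)}{\xi-z}\,d\xi .
\]
It follows that $|U_a(z)|\le C\|c\|_E|\Im z|^{-k}$ for $|z|\le5$ and $a=0,1$, with an integer $k=k(\beta)$.

If $\phi\in C^{k+1}[-4,4]$, then Taylor's formula and a cutoff extend $\phi|_{[-3,3]}$ to a function $\tilde\phi$ supported in $|z|\le5$ with $|\bar\partial\tilde\phi|\le C\|\phi\|_{C^{k+1}}|\Im z|^k$. By the Cauchy--Green formula,
\[
\Big|\sum c_xv_E(x)^a\phi(x)\Big|=\frac1\pi\Big|\iint\bar\partial\tilde\phi\;U_a\Big|\le C\|\phi\|_{C^{k+1}}\|c\|_E .
\]
Apply this in each variable and take $R=2k+2$.
\end{proof}

\begin{proposition}\label{prop:thick}
Let $\gamma_j(t,x)$, for $1\le j\le N$, $0\le t\le T$ and $|x|\le1$, be unit vectors in a Hilbert space. Suppose that
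\begin{itemize}
\item[(i)] $t\mapsto\gamma_j(t,\cdot)$ is piecewise $C^1$ with values in $C^{R(\beta)+2}$,
\item[(ii)] $s_j(t):=\Im\langle\partial_x\gamma_j(t,0),\gamma_j(t,0)\rangle>0$,
\item[(iii)] the paths $\gamma_j(t,0)$ form an admissible motion with dilation $\Lambda$.
\end{itemize}
Then there are $\alpha_j>0$ and, for each $A$, an $\eps_0>0$ with the following property. If $0<\eps<\eps_0$ and $E\subset[-1,1]$ is $(A,\beta)$-thin, there are a strictly increasing $2$-Lipschitz map $\phi:E\to[-3,3]$ and an admissible motion with duration $T$ and dilation $3\Lambda$ which takes
\[
\gamma_j(0,\eps\alpha_j\phi(x))\quad\text{to}\quad\gamma_j(T,\eps x)\qquad(1\le j\le N,\ x\in E).
\]
\end{proposition}

\begin{proof}
Let $\chi$ and $\Pi$ be the rate and the Pick matrix in (iii). Put
\[
\alpha_j(t)=\frac{s_j(T)}{s_j(t)}\exp\Big(-\int_t^T\chi\Big),\qquad \tilde\gamma_j(t,x)=\gamma_j(t,\alpha_j(t)x),\qquad \alpha_j=\alpha_j(0).
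\]
For small $x,y$ we can write
\[
1-\langle\tilde\gamma_j(t,x),\tilde\gamma_j(t,y)\rangle=-i(x-y)g_j(t,x,y).
\]
Here $g_j(t,0,0)=\alpha_j(t)s_j(t)>0$ has logarithmic derivative $\chi$.

Let $\mu=1/(8T)$. Move the points of $E$ by the system $\dot x=\mu v_{E(t)}(x)$, where $E(t)$ is the set of their positions and $E(T)=E$. A solution exists by Peano's theorem. The smallest point stays fixed, and by \eqref{eq:S} distances change by a factor of at most $e^{1/2}$. So $E(t)\subset[-3,3]$ is $(2A,\beta)$-thin, and $\phi:x(T)\mapsto x(0)$ has the stated properties.

For small $\eps$ the paths $w=\tilde\gamma_j(t,\eps x(t))$ form a motion, with velocities $\partial_t\tilde\gamma_j+\eps\mu v\,\partial_x\tilde\gamma_j$, where $v=v_{E(t)}$. For two of them with the same index $j$, \eqref{eq:S} gives
\[
\frac d{dt}\log(1-\langle w,w'\rangle)=\mu S_{E(t)}(x,y)+\frac d{dt}\log g_j(t,\eps x,\eps y).
\]
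The right side makes sense for $x=y$ as well, and there it is at most $\chi+4\mu+O(\eps)$. Use these values in place of the rate on the diagonal of the new Pick matrix. Its entry at $(j,x),(k,y)$ is then
\[
\Pi_{jk}(t)+\delta_{jk}\,\mu S_{E(t)}(x,y)+\sum_{a,b\in\{0,1\}}v(x)^av(y)^bK_{jk}^{ab}(t,x,y).
\]
Each $K^{ab}_{jk}$ has the form $F(t,\eps x,\eps y)-F(t,0,0)$ or $\eps^{a+b}F(t,\eps x,\eps y)$ with $a+b\geq1$, where $F$ does not depend on $E$ or $\eps$. So its $C^R$ norm on $[-4,4]^2$ is $O(\eps)$, uniformly in $t$.

The first term is positive semidefinite. By Lemma \ref{lem:dom}, the second term dominates the third when $\eps$ is small. Hence the Pick matrix for the larger rate $\chi+(\log3)/T$ is positive definite.
\end{proof}

\section{A self-similar motion}\label{sec:cascade}

This section produces the gain over the Koebe flow.

\begin{theorem}\label{thm:gain}
For every $M>0$ there are $l>N\ge2$, distinct $\theta_1,\dots,\theta_N\in[-\frac12,\frac12]$ and an admissible motion in $\C^l$ from $e^{i\theta_j}e_0$ to $e_j$, $1\le j\le N$, whose duration $T$ and dilation $\Lambda$ satisfy $Ne^T\ge M\Lambda^2$.
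\end{theorem}

The points will move on a helix in $L^2(0,\infty)$ whose frequencies grow like $e^{\chi t}$, and we need $\chi<1$. Admissibility reduces to the following statement, in which $*$ denotes convolution on the half-line.

\begin{proposition}\label{prop:profile}
There is $\sigma\in(2,3)$ such that for every $R\ge1$ there are probability densities $p,q$ on $(0,\infty)$ with these properties. The function $p$ is positive and Lipschitz, $p(0+)=0$, $p(\xi)=O(\xi^{-R})$, the function $\lambda:=(\xi p)'/p$ is bounded, and almost everywhere
\begin{gather}
(\xi p)'=q-q*p,\label{eq:ren}\\
(\sigma+\lambda)^2p\le4\sigma q .\label{eq:ineq}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:gain}]
Let $\chi=2/\sigma$ and fix $\beta\in(2-\sigma/2,1)$. Choose $p$ with $\int\xi^{2R(\beta)+4}p<\infty$. In $\ell^2\oplus L^2(0,\infty)$, with $e_0,e_1,\dots$ the basis of $\ell^2$, consider the unit vectors
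\[
w(t,x)(\xi)=e^{-\chi t/2}\sqrt{p(e^{-\chi t}\xi)}\;e^{ix\xi}.
\]
They are $C^1$ in $t$ because $\lambda$ is bounded. We write $\hat p(\theta)=\int p(\xi)e^{i\theta\xi}d\xi$. All constants below are independent of $N$.

(i) The set $E=\{jN^{-1/\beta}:1\le j\le N\}$ is $(2,\beta)$-thin, since $\min\{N,N^{1-1/\beta}/\delta\}\le\delta^{-\beta}$. Apply Proposition \ref{prop:thick} to the single family
\[
\gamma(t,x)=\cos t\;e^{ix}e_0+\sin t\;w(0,x),\qquad0\le t\le\pi/2,
\]
noting that a single path is admissible for any large rate. With a fixed small $\eps$ we get an admissible motion with dilation $C$ from points $e^{i\theta_j}e_0$, $|\theta_j|\le\frac12$, to the points $w(0,x_j)$, where $x_j=\eps jN^{-1/\beta}$.

(ii) Follow the paths $w_j=w(t,x_j)$ until the time $T_0$ with $e^{\chi T_0}=N^{1/\beta}/\eps$. For $\theta=e^{\chi t}(x_j-x_k)$ we have $\langle w_j,w_k\rangle=\hat p(\theta)$. By \eqref{eq:ren},
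\[
\frac d{dt}\log(1-\hat p(\theta))=\frac{-\chi\theta\hat p\,'(\theta)}{1-\hat p(\theta)}=\chi\hat q(\theta).
\]
Also $w_j-\dot w_j=(1+\lambda(e^{-\chi t}\xi)/\sigma)w_j$. Since $\hat q(0)=1$, all entries of the Pick matrix for the rate $\chi$ are given by
\[
\int_0^\infty\Big(\frac2\sigma q-\frac12\Big(1+\frac\lambda\sigma\Big)^2p\Big)e^{i\theta\xi}\,d\xi .
\]
By \eqref{eq:ineq} this matrix is positive semidefinite. So the motion is admissible with dilation $2e^{\chi T_0}$.

(iii) The end points $w_j$ satisfy $\langle w_j,w_k\rangle=\hat p(j-k)$. Follow $\cos t\;w_j+\sin t\;e_j$ for $0\le t\le\pi/2$. Since $\sup_{j\ne0}|\hat p(j)|<1$, the off-diagonal entries of the Pick matrix are $O(|\hat p(j-k)|)$. As $|p'|\le Cp/\xi$, the $2\pi$-periodization of $p$ is Lipschitz, so $\sum|\hat p(j)|<\infty$. By diagonal dominance this motion is admissible with dilation $C$.

For the concatenation of the three motions,
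\[
Ne^T\Lambda^{-2}\ge cN^{1+(\sigma/2-2)/\beta}\to\infty\qquad(N\to\infty).
\]
Fix a large $N$. Project the paths onto a large finite-dimensional subspace containing $e_0,\dots,e_N$ and normalize them. Positions and velocities change uniformly little, so the motion remains admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
We construct $p$ and $q$ from left to right. Put
\[
g=\xi p,\quad B=1-\int_0^\xi p,\quad\nu=\int_0^\xi q,\quad\kappa=1-\nu,\quad\rho=\frac qp,\quad r=\frac{q*p}{p}.
\]
Then \eqref{eq:ren} says $\lambda=\rho-r$, and \eqref{eq:ineq} is equivalent to $(\sigma-\lambda)^2\le4\sigma r$. From \eqref{eq:ren} we obtain, one after the other,
\begin{equation}\label{eq:ids}
g=q*B,\qquad\xi B=\kappa*B,\qquad\xi g=(\xi q+q*\kappa)*B .
\end{equation}

\emph{Step 1: the interval $(0,2]$.} Let $p=\frac34\xi^{\sigma-1}\exp(-2(\xi/2)^{\sigma/2})$, and let $q$ solve the linear Volterra equation \eqref{eq:ren}. Then $\lambda=\sigma-\sigma(\xi/2)^{\sigma/2}$, and \eqref{eq:ineq} becomes $r\ge\frac\sigma4(\xi/2)^\sigma$.

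For $\sigma=2$ we have $p=\frac34\xi e^{-\xi}$, and the Laplace transform gives
\[
\nu=2e^{-\xi}\Big(\cosh\frac{\sqrt3\,\xi}2-1\Big),\qquad
r=2\sum_{k\ge2}\Big(\frac34\Big)^{k-1}\frac{\xi^{2k-2}}{(2k-1)!}\Big(1-\frac\xi{2k}\Big).
\]
Consequently $\rho=2-\xi+r\ge0.6$, where
\begin{equation}\label{eq:r}
0.15\,\xi^2\le\frac{\xi^2}4-\frac{\xi^3}{16}+\frac{\xi^4}{160}\le r\le\frac{\xi^2}4 .
\end{equation}
It follows that $p<0.276$, $q<0.38$ and $\xi q<0.407$ on $(0,2]$. Put
\[
\rho_1=\frac\sigma4,\qquad\kappa_\infty=\kappa(2)-\rho_1B(2),\qquad b(\xi)=\int_{\min\{\xi,2\}}^2(q-\rho_1p)\ge0 .
\]
The explicit formulas for $\sigma=2$ give
\begin{gather*}
g(2)=0.4060\ldots,\qquad B(2)=0.5545\ldots,\qquad\nu(2)=0.5182\ldots,\\
\kappa_\infty=0.2045\ldots,\qquad\int_0^2b=0.245\ldots,\qquad B(2)-g(2)\log2=0.2730\ldots
\end{gather*}
Finally let $\vartheta(x)=g(\min\{x,2\})/g(2)$ and $\vartheta_1(x)=\vartheta(\min\{x,\frac34\})$. Both functions are nondecreasing, and $\vartheta_1<\frac12$. We have $\rho>1$ on $(0,1]$, $\rho\vartheta>0.83\cdot0.67$ on $[1,\frac32]$, and $\rho\vartheta>0.59\cdot0.92$ on $[\frac32,2]$. Hence $\rho\vartheta\ge\vartheta_1$. Moreover,
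\begin{align*}
(q*\vartheta)(2)&\ge\frac3{16}\int_0^2x(2-x)^2\Big(2-x+\frac{x^2}4-\frac{x^3}{16}\Big)dx=\frac{47}{140}>0.335,\\
(p*\vartheta_1)(2)&=\frac{27}{256}\Big(e^{5/4}-\frac94\Big)+\frac3{16}\int_0^{3/4}x^2(2-x)\,dx>0.168 .
\end{align*}
The functions $\rho$ and $r/\xi^\sigma$ extend continuously to $(\sigma,\xi)\in[2,3]\times[0,2]$. Since $0.15>\frac18$, we can fix $\sigma>2$ so close to $2$ that \eqref{eq:ineq} and $\rho>\rho_1$ hold on $(0,2]$, and that the finitely many strict numerical inequalities used here and in Step 2 remain valid.

\emph{Step 2: a solution with $\int q<1$.} For $\xi>2$ we impose $q=\rho_1p$. On each interval $[2^j,2^{j+1}]$, \eqref{eq:ren} is then a linear Volterra equation, so $p$ extends continuously to $(0,\infty)$. We have
\[
\kappa=\kappa_\infty+\rho_1B+b ,
\]
so the first two identities in \eqref{eq:ids} show that $p$ and $B$ have no first zero. We claim that
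\begin{equation}\label{eq:claim}
\rho_1<r<4.1\qquad\text{on }[2,\infty).
\end{equation}
This gives $-2\sigma<\lambda<0$ for $\xi>2$, and hence \eqref{eq:ineq}.

We start from
\begin{equation}\label{eq:rg}
rg=\xi\,(q*p)=(\rho g)*p+q*g .
\end{equation}
The inequality $\rho\vartheta\ge\vartheta_1$ holds beyond $2$ as well. If $g$ is nonincreasing on $[2,\xi]$, then $g(x)\ge\vartheta(x)g(\xi)$ for $x\le\xi$, and therefore
\[
r(\xi)\ge(p*\vartheta_1+q*\vartheta)(\xi)\ge(p*\vartheta_1+q*\vartheta)(2)>0.503>\rho_1 .
\]
As $g'=(\rho_1-r)p$, it follows by continuity that $r>\rho_1$ and $g$ decreases on all of $[2,\infty)$. In particular $B(4)\ge B(2)-g(2)\log 2>0.273$.

Next we show that $g<2B$. Let $\Phi=\xi q+q*\kappa$. On $(0,2]$ we have $\Phi<0.407+0.519<2\kappa$. For $\xi>2$,
\[
\Phi=2\rho_1g+\kappa_\infty\nu+q*b,\qquad\kappa_\infty\nu<0.164 .
\]
On $(2,4]$ this gives
\[
\Phi<0.407+0.164+0.38\cdot0.246<0.408+0.273<2\kappa .
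\]
For $\xi\ge4$ we have $q*b\le\rho_1p(2)\int b<0.026$, so
\[
\Phi<\rho_1g+0.204+0.164+0.026<\rho_1g+2\kappa_\infty ,
\]
which is at most $2\kappa$ as long as $g\le2B$. At a first point with $g=2B$, \eqref{eq:ids} would thus give $\xi g=\Phi*B<2\kappa*B=2\xi B$. So there is no such point.

On $[2,4]$ we now get $r=\xi(q*p)/(q*B)\le4\cdot0.276/0.273<4.1$. For $\xi\ge4$,
\[
q*g-(\rho g)*p=\int_0^2(q-\rho_1p)(x)\,p(\xi-x)\,(\xi-2x)\,dx\ge0,
\]
because $\int_0^\xi p(x)p(\xi-x)(\xi-2x)\,dx=0$. By \eqref{eq:rg}, $rg\le2\,q*g\le4\,q*B=4g$. This proves \eqref{eq:claim}.

Since $g$ decreases and $g/\xi$ is integrable, $g\to0$. Since $g\ge\nu B$, also $B\to0$, and $\nu\to\nu_\infty:=1-\kappa_\infty<1$.

\emph{Step 3: the tail.} Let $L$ be large and $\delta=Lq(L)$. Keep $p,q$ on $(0,L]$ and redefine
\[
q(\xi)=\frac\delta\xi\min\{1,(L'/\xi)^R\}\qquad(\xi\ge L),
\]
where $L'$ is determined by $\int q=1$. As $L\to\infty$ we have $\delta\to0$ and $L'/L\to\infty$. Continue $p$ by \eqref{eq:ren}. Since $\kappa>0$, \eqref{eq:ids} again shows that $p,B>0$. Below, constants do not depend on $L$, and $o(1)$ refers to $L\to\infty$, uniformly in $\xi$.

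Differentiating the last identity in \eqref{eq:ids} gives
\begin{equation}\label{eq:tau}
\lambda=\frac{\tau*B}{q*B},\qquad\tau:=(\xi q)'-q*q,
\end{equation}
where $\tau$ is a finite measure with an atom at $2$. On $(2,\infty)$ the function $q$ decreases and $|\xi q'|\le Cq$. Hence $q*q\le Cq$ and $|\tau|\le Cq$ there. For $\xi\ge3$, the interval $[0,2]$ contributes at most $CB(\xi-2)\le C(q*B)(\xi)$ to $|\tau*B|$. Thus $|\lambda|\le C$. It follows that $g\le C\int_\xi^{2\xi}p\le CB$, and so
\begin{equation}\label{eq:doub}
B(\xi-x)\le(1+Cx/\xi)B(\xi)\qquad(0\le x\le\xi/2).
\end{equation}

Let $L\le\xi\le L'$. Split the integrals in \eqref{eq:tau} according to the argument $x$ of $\tau$ and $q$.
\begin{itemize}
\item By \eqref{eq:doub}, the range $x\le\sqrt L$ contributes $(-\nu_\infty^2+o(1))B(\xi)$ to the numerator and $(\nu_\infty+o(1))B(\xi)$ to the denominator.
\item The range $\sqrt L<x\le L$ contributes $o(B(\xi))$ to both. For $x\le\xi/2$ this follows from \eqref{eq:doub}. Larger $x$ occur only if $\xi\le2L$. By \eqref{eq:ids} they contribute at most $Cq(L/2)\int_0^\xi B\le Cq(L/2)\,\xi B(\xi)/\kappa(2L)\le C\delta B(\xi)$.
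\item For $L<x\le\xi$ we have $\tau=-q*q$ and
\[
(q*q)(x)\le2q(x)\Big(1+\frac Cx\int_0^xyq(y)\,dy\Big)\le3q(x).
\]
\end{itemize}
Therefore $-3\le\lambda\le0$ on $[L,L']$. So $g$ does not increase, $\rho=\delta/g\ge\rho_1$, and \eqref{eq:ineq} holds.

Let $\xi\ge L'$. For $x\ge L$ we have $B(x)\le B(L)$ and $\kappa(x)\le\delta(1+\log^+(L'/x))$. So the means of $B$ and $\kappa$ over $[0,\xi]$ are $o(1)$. Split the convolution $\xi B=\kappa*B$ at $\xi/2$ and use \eqref{eq:doub}. This gives $B(\xi)=o(1)(\kappa(\xi/2)+B(\xi))$, whence $B(\xi)=o(\xi q(\xi))$. In the same way,
\[
g(\xi)\le B(\xi/2)+q(\xi/2)\int_0^\xi B=o(\xi q(\xi)).
\]
Thus $p=o(q)$ on $[L',\infty)$. Since $|\lambda|\le C$, \eqref{eq:ineq} holds there if $L$ is large. Finally $p=O(\xi^{-R})$, and $\int p=1$ because $B\to0$.
\end{proof}

\section{Merging of boundary points}\label{sec:merge}

To bring the points back we use a second kind of vector field, built from the quadratic form $\omega(z)=z_1^2+\dots+z_n^2$. All constants in this section are independent of $n$ and $N$.

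For a finite set $\Psi\subset[-\frac14,\frac14]$ let $d(\omega)$ be the distance from $\omega$ to $\mathcal E=\{e^{2i\psi}:\psi\in\Psi\}$, and let
\[
p_\Psi(\omega)=\int_{|\xi|=1}\frac{\xi+\omega}{\xi-\omega}\,d(\xi)^2|d\xi|\Big/\int_{|\xi|=1}d(\xi)^2|d\xi| .
\]
The denominator is comparable to $1$, and $d(\xi)\le|\xi-\zeta|$ for $\zeta\in\mathcal E$. So $p_\Psi$ has a purely imaginary radial limit $-iV_\Psi(\psi)$ at $\zeta=e^{2i\psi}\in\mathcal E$, which depends continuously on the points of $\Psi$, and
\begin{equation}\label{eq:V}
\Re p_\Psi(r\zeta)\le C(1-r),\qquad|V_\Psi(\psi)-V_\Psi(\psi')|\le C|\psi-\psi'|,\qquad|V_\Psi|\le C\operatorname{diam}\Psi .
\end{equation}
The last estimate uses $|d(\zeta e^{it})-d(\zeta e^{-it})|\le\operatorname{diam}\mathcal E$. With $s=\sqrt{1-|\omega|^2}$ we also have
\begin{equation}\label{eq:Rep}
\Re p_\Psi(\omega)\ge c\,(s^2+d(\omega)^2).
\end{equation}
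Indeed, Harnack's inequality gives $\Re p_\Psi\ge s^2/4$, which suffices if $d(\omega)\le4(1-|\omega|)$. Otherwise $d\ge d(\omega)/2$ on the arc of length $1-|\omega|$ nearest to $\omega$, and this arc has harmonic measure at least $c$.

\begin{lemma}\label{lem:lie}
Let $b:\R\to\R$ be smooth and odd, and let it act on vectors coordinatewise. There is $\mu=\mu(b)>0$ with the following property. Suppose that
\begin{itemize}
\item[(i)] $\Psi\subset[-\frac14,\frac14]$ is $(1,\frac12)$-thin,
\item[(ii)] $X:\C^n\times\C^n\to\C^N$ is symmetric and bilinear with real coefficients, and $\|X(z,z')\|\le\|z\|\|z'\|$,
\item[(iii)] $A(y)=\sum_{j=1}^Ny_jA_j$ with real antisymmetric $n\times n$ matrices $A_j$, and $\|A(y)\|\le2\|y\|$ for $y\in\R^N$.
\end{itemize}
Then there is an $h\in\M$ which, for all $\psi\in\Psi$ and all unit vectors $x\in\R^n$, has at $e^{i\psi}x$ the rate $C$ and the velocity
\[
e^{i\psi}\big(iV_\Psi(\psi)x+\mu A(b(X(x,x)))x\big).
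\]
\end{lemma}

\begin{proof}
Let $F$ be the outer function in the unit disk with $|F|=d$ on the circle. Then $|F|\le d$ in the disk. By thinness $1/F$ has bounded norm in $H^{1/4}$, so its Taylor coefficients grow at most polynomially. Let $D_k=1-FF_k$, where $F_k$ is the Taylor polynomial of $1/F$ of degree $2k^2$. With the Schwarz lemma we get
\begin{equation}\label{eq:D}
|D_k(\omega)-1|\le Ck^Cd(\omega),\qquad|D_k(\omega)|\le Ck^C|\omega|^{2k^2}\le Ck^Ce^{-k^2s^2}.
\end{equation}
Expand $b(y)=\sum_{k\text{ odd}}b_k\mathcal T_k(y/4)$ on $[-4,4]$ in Chebyshev polynomials. The $b_k$ decrease faster than any power. With $\omega=\omega(z)$ and $\mathcal X=X(z,z)/\omega$ define
\[
Y(z)=\sum_{k\text{ odd}}b_kD_k(\omega)\,\mathcal T_k(\mathcal X/4),\qquad h(z)=-p_\Psi(\omega)z+\mu A(Y(z))z .
\]
Every term of $Y$ is holomorphic on $\B^n$ and vanishes at $0$.

Write $z=e^{i\alpha}(x+iy)$ with real vectors $x\perp y$ and $|\omega|=\|x\|^2-\|y\|^2$. Then $2\|x\|\|y\|=\sqrt{\|z\|^4-|\omega|^2}\le s\|z\|^2$. Hence $\|\mathcal X\|\le1/|\omega|$ and $\|\Im\mathcal X\|\le s/|\omega|$.

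Suppose that $|\omega|\ge\frac12$. We have $\mathcal T_k(0)=0$, and $|\mathcal T_k'(\zeta)|\le Cke^{Ck|\Im\zeta|}$ for $|\zeta|\le\frac12$. Therefore, in the Euclidean norm of $\C^N$,
\[
\|\mathcal T_k(\Re\mathcal X/4)\|\le Ck,\qquad\|\mathcal T_k(\mathcal X/4)-\mathcal T_k(\Re\mathcal X/4)\|\le Ckse^{Cks}.
\]
Together with \eqref{eq:D} this yields
\begin{equation}\label{eq:Y}
\|Y-b(\Re\mathcal X)\|\le C(s+d(\omega)).
\end{equation}
If $|\omega|\le\frac12$, then $\|\mathcal T_k(\mathcal X/4)\|\le(3/|\omega|)^k$, so $\|Y\|\le C\le Cs$. Thus the series converges uniformly, and $\|\Im Y\|\le C(s+d)$ on $\B^n$. By antisymmetry,
\[
|\Re\langle A(Y)z,z\rangle|=2|\langle A(\Im Y)x,y\rangle|\le Cs(s+d)\|z\|^2 .
\]
In view of \eqref{eq:Rep}, $h\in\M$ if $\mu$ is small. On the radius $z=re^{i\psi}x$ we have $\mathcal X=X(x,x)$ and $\langle A(Y)z,z\rangle=0$. The velocity and the rate now follow from \eqref{eq:Y} and \eqref{eq:V}.
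\end{proof}

From now on $\C^n=\C^l\otimes M_{N+1}$ with $l>N$. We let $\mathcal U$ be the set of unit vectors $u=(u_0,\dots,u_N)\in\R^{N+1}$ whose angle with $e_0$ is at most $\pi/12$.

\begin{proposition}\label{prop:merge}
There are absolute constants $T_1,C_1\ge1$ with the following property. Let $\eps<\eps_0(N)$, and let $\Psi\subset[-\eps,\eps]$ be such that $\Psi/\eps$ is $(N,\frac12)$-thin. Then there are a strictly increasing $C_1$-Lipschitz map $\phi:\Psi\to[-C_1\eps,C_1\eps]$ and a map reachable in time $T_1$ which carries
\[
e^{i\phi(\psi)}e_j\otimes uu^\top\quad\text{to}\quad e^{i\psi}e_0\otimes\tilde u\tilde u^\top
\]
with dilation $C_1$, for all $\psi\in\Psi$, $1\le j\le N$ and $u\in\mathcal U$. Here $\tilde u=\tilde u(j,u)\in\mathcal U$.
\end{proposition}

\begin{proof}
For $y\in\R^N$ let $J(y)=\sum y_j(e_je_0^\top-e_0e_j^\top)$. It has norm $\|y\|$ and acts on both $\C^l$ and $\C^{N+1}$. Let $A'(y)$ replace each $Z_i$ by $J(y)Z_i-Z_iJ(y)$, and let $A''(y)=J(y)\otimes\id$. Put $\Sigma(z)=\sum Z_iZ_i^\top$. Starting from $x=e_j\otimes uu^\top$, we follow three flows of the form $\dot x=A(b(X(x,x)))x$. In each of them $1\le k\le N$, and $X$ satisfies Lemma \ref{lem:lie}\,(ii) by the Cauchy--Schwarz inequality.

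(a) Take $X_k(z,z)=\operatorname{tr}Z_kZ_k^\top$, $b=\id$ and $A=A'$, for time $\pi/3$. The factor $e_j$ stays fixed, and $u$ is rotated through $\pi/3$ in the plane of $e_0,e_j$. Afterwards $u_j^2\ge\frac12$, $u_k^2<\frac1{10}$ for $k\ne0,j$, and the angle between $u$ and $e_0$ is at most $5\pi/12$.

(b) Take $X_k(z,z)=\Sigma(z)_{kk}$ and $A=-A''$, for time $\pi/2$, with $b=0$ on $[0,\frac1{10}]$ and $b=1$ on $[\frac12,1]$. Along the path $X_k=u_k^2$. So $u$ stays fixed and $e_j$ is rotated to $e_0$.

(c) Take $X_k(z,z)=\Sigma(z)_{0k}$, $b=\id$ and $A=-A'$, for time $3$. Now $X_k=u_0u_k$, and each quotient $u_k/u_0$ decays like $e^{-t}$. Since $e^{-3}\tan\frac{5\pi}{12}<\tan\frac\pi{12}$, the final vector lies in $\mathcal U$.

Slow these flows down by the factors $\mu$ of Lemma \ref{lem:lie}, and call the total time $T_1$. Solve $\dot\psi=V_{\Psi(t)}(\psi)$ backwards from $\Psi(T_1)=\Psi$. By \eqref{eq:V} and Gronwall's lemma, $\psi(T_1)\mapsto\psi(t)$ is increasing and $C$-bi-Lipschitz, with values in $[-C\eps,C\eps]$. For small $\eps$, Remark \ref{rem:thin} shows that each $\Psi(t)$ is $(1,\frac12)$-thin. Apply Lemmas \ref{lem:lie} and \ref{lem:julia} to the paths $e^{i\psi(t)}x(t)$, and let $\phi:\psi(T_1)\mapsto\psi(0)$.
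\end{proof}

\section{Large coefficients in $\Sn$}\label{sec:lower}

We first combine the preceding constructions into a cycle which can be repeated.

\begin{proposition}\label{prop:cycle}
There are $l>N\ge2$, $T>0$ and $\Lambda>1$ with $Ne^T>\Lambda^2$ such that the following holds. For every $(N,\frac12)$-thin $\Theta\subset[-1,1]$ there are strictly increasing maps $\phi_1,\dots,\phi_N:\Theta\to[-1,1]$ and a map $\varphi$ reachable in time $T$ such that
\begin{itemize}
\item[(a)] the sets $\phi_j(\Theta)$ lie in disjoint intervals and their union is $(N,\frac12)$-thin;
\item[(b)] for all $j$, $\theta\in\Theta$ and $u\in\mathcal U$, the map $\varphi$ carries $e^{i\phi_j(\theta)}e_0\otimes uu^\top$ with dilation $\Lambda$ to a point $e^{i\theta}e_0\otimes\tilde u\tilde u^\top$ with $\tilde u\in\mathcal U$.
\end{itemize}
\end{proposition}

\begin{proof}
Take the motion $(w_j)$ of Theorem \ref{thm:gain} for some $M>(6C_1)^2$, with duration $T_0$ and dilation $\Lambda_0$. Let $\eps$ be small. Its choice will depend on this motion but not on $\Theta$. We describe three maps, beginning with the one which is applied last.

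The Koebe field $h(z)=-\sum e_i\otimes(I-Z_0)(I+Z_0)^{-1}Z_i$ belongs to $\M$. At $w=e^{i\theta}e_0\otimes uu^\top$ it has velocity $i\tan(\theta/2)w$ and rate $\frac12\cos^{-2}(\theta/2)$. In time $2\log(1/\eps)$ the equation $\dot\theta=\tan(\theta/2)$ takes $\psi(\theta)=2\arcsin(\eps\sin(\theta/2))$ to $\theta\in[-1,1]$. The rate is largest on the path ending at $\theta=1$, where the exponential of its integral is $1/\psi'(1)\le2/\eps$. So Lemma \ref{lem:julia} realizes these paths with dilation $2/\eps$.

The map $\psi$ is odd and $\eps$-Lipschitz. Hence Proposition \ref{prop:merge} applies to $\Psi=\psi(\Theta)$ and gives the middle map and a function $\phi$.

The set $E=\phi(\Psi)/(C_1\eps)\subset[-1,1]$ is $(N,\frac12)$-thin. Apply Proposition \ref{prop:thick} to $\gamma_j(t,x)=e^{ix}w_j(t)$, with $C_1\eps$ in place of $\eps$, and then apply Theorem \ref{thm:pick}. We obtain a map reachable in time $T_0$ which carries $e^{i\phi_j(\theta)}e_0\otimes uu^\top$ to $e^{i\phi(\psi(\theta))}e_j\otimes uu^\top$ with dilation $3\Lambda_0$. Here $\phi_j=\theta_j+O(\eps)$ is strictly increasing and $O(\eps)$-Lipschitz. For small $\eps$, (a) follows from Remark \ref{rem:thin}.

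The composition satisfies (b) with $T=T_0+T_1+2\log(1/\eps)$ and $\Lambda=6C_1\Lambda_0/\eps$. Finally $Ne^T\Lambda^{-2}\ge M/(6C_1)^2>1$.
\end{proof}

To pass to a single coefficient we adapt a perturbation argument of Carleson and Jones \cite{CJ}.

\begin{lemma}\label{lem:cj}
Let $f\in\Sn$, $\|w\|=1$ and $g(\zeta)=\langle f(\zeta w),w\rangle$. For $m\ge2$ put $\tau=1/(4m)$ and $\varrho=1-(\log m)^2/m$. Then
\[
\frac1{2\pi}\int_0^{2\pi}|g'(\varrho e^{-\tau}e^{i\theta})|\,d\theta\le8mA_n(m)+C .
\]
\end{lemma}

\begin{proof}
Let $b$ be a polynomial of degree at most $2m$ with $b(0)=0$ and $|b|\le1$ on the unit disk. For $|\lambda|\le\frac12$ and $0\le s\le\tau$ put
\[
\psi_s(\zeta)=\zeta e^{-s(1-\lambda b(\zeta))},\qquad p_s=\frac{1-\lambda b}{1+s\lambda\zeta b'} .
\]
Bernstein's inequality gives $|s\lambda\zeta b'|\le\frac14$, so $\Re p_s>0$. Also $p_s(0)=1$ and $\partial_s\psi_s=-\zeta\psi_s'p_s$. Hence the field $-p_{\tau-t}(\langle z,w\rangle)z$ moves $\zeta w$ to $\psi_\tau(\zeta)w$ in time $\tau$. Continuing with the field of $f$, we see that the $m$-th coefficient of $e^\tau g\circ\psi_\tau$ has modulus at most $A_n(m)$.

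Let $F(\zeta)=g'(e^{-\tau}\zeta)$. The $\lambda$-derivative of $e^\tau g\circ\psi_\tau$ at $\lambda=0$ is $\tau\zeta bF$. By Cauchy's estimate in $\lambda$, the coefficient of $\zeta^{m-1}$ in $bF$ has modulus at most $8mA_n(m)$.

Let $\sigma_j$ denote the Fej\'er mean of degree $j$. For $j\le m-2$ and any function $u$ on the circle with $|u|\le1$, we may take $b=\zeta^{m-1}\overline{\sigma_ju}$. By duality, $\|\sigma_jF\|_1\le8mA_n(m)$. For the remaining $j$ we use $\|\sigma_jF\|_1\le\|F\|_\infty\le Cm^3$, which follows from \eqref{eq:growth}. Now
\[
F(\varrho\zeta)=(1-\varrho)^2\sum_{j\ge0}(j+1)\varrho^j\sigma_jF(\zeta)
\]
is a convex combination in which the terms with $j>m-2$ have total weight $O(me^{-(\log m)^2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take the data of Proposition \ref{prop:cycle}. Let $n_0=l(N+1)^2$ and $w=e_0\otimes e_0e_0^\top$, and define $\eps>0$ by $Ne^T=\Lambda^{2+2\eps}$. Put $\Theta_0=\{-1,1\}$. Given $\Theta_k$, apply the proposition to it and let $\Theta_{k+1}=\bigcup_j\phi_j(\Theta_k)$.

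Compose the first $J$ of the resulting maps in reverse order. This gives a map $\varphi$, reachable in time $JT$, which carries each point $e^{i\theta}w$, $\theta\in\Theta_J$, with dilation $\Lambda^J$ to a point
\[
w'=e^{\pm i}e_0\otimes uu^\top,\qquad u\in\mathcal U .
\]
By (a), the set $\Theta_J$ has $2N^J$ points and the signs alternate along it. Note that $\pm\Im\langle w',w\rangle=u_0^2\sin1>0.7$.

Let $1-r\le\Lambda^{-J}/100$. Then $H_{w'}(\varphi(re^{i\theta}w))\le\frac1{100}$, so $\|\varphi(re^{i\theta}w)-w'\|\le0.2$ by \eqref{eq:horo}. Thus $\Im\langle\varphi(re^{i\theta}w),w\rangle$ is alternately below $-\frac12$ and above $\frac12$ along $\Theta_J$. For $f=e^{JT}\varphi\in\mathcal S^0_{n_0}$ and $g(\zeta)=\langle f(\zeta w),w\rangle$ we conclude that
\[
\int_0^{2\pi}|g'(re^{i\theta})|\,d\theta\ge(Ne^T)^J=\Lambda^{(2+2\eps)J}.
\]
Given a large $m$, take $r=\varrho e^{-\tau}$ as in Lemma \ref{lem:cj}, and take the largest permitted $J$. Then $\Lambda^J\ge cm/(\log m)^2$, and the lemma gives $A_{n_0}(m)\ge m^{1+\eps}$ for all large $m$. Since $A_n(m)$ is nondecreasing in $n$, the proof is complete.
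\end{proof}

\section{The upper bound}\label{sec:upper}

All constants in this section are absolute. We begin with a rigidity property of the quadratic terms in $\M$.

\begin{lemma}\label{lem:rigid}
Let $h(z)=-z+Q(z)+O(\|z\|^3)$ belong to $\M$, with $Q$ quadratic. Then $\|Q(w)\|\le C$ for $\|w\|=1$. If $\delta>0$ and $\Re\langle Q(w),w\rangle\ge2-\delta$, then $\|Q(w)-2w\|\le C\delta^{1/6}$.
\end{lemma}

\begin{proof}
The function $p(\zeta)=-\langle h(\zeta w),w\rangle/\zeta=1-\langle Q(w),w\rangle\zeta+\dots$ has positive real part. So $|\langle Q(w),w\rangle|\le2$, and under the hypothesis $|\langle Q(w),w\rangle-2|^2\le4\delta$. Let $w'\perp w$ be a unit vector and write $\langle h(\zeta w),w'\rangle=\sum a_j\zeta^j$. Then $a_1=0$, and we have to estimate $a_2$.

For $0<r<1$ and $s=\sqrt{1-r}$ put
\[
U(\theta,\alpha)=-\Re\langle h(z),z\rangle\ge0,\qquad z=re^{i\theta}w+se^{i\alpha}w'.
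\]
The mean of $U$ is $r^2+s^2\le1$. For $j\ge1$ its Fourier coefficient at $e^{ij\theta-i\alpha}$ is $-sr^ja_j/2$. Taking $r=1-1/j$ gives $|a_j|\le C\sqrt j$, which proves the first claim.

We may now assume $\delta<\frac12$ and take $r=1-\delta$. The mean of $(2+2\cos\theta)U\ge0$ is
\[
r^2\big(2-r\Re\langle Q(w),w\rangle\big)+O(s^2)\le C\delta ,
\]
and it bounds all Fourier coefficients of this function. So the sequence $b_j=(-r)^ja_j$, $j\ge1$, has second differences $O(\sqrt\delta)$. Since $b_1=0$, we get $(j-1)|b_2|\le C\sqrt j+Cj^2\sqrt\delta$. Choose $j=\lceil\delta^{-1/3}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $f=\lim e^t\varphi_t^G$, and let $Q_t$ be the quadratic part of $G(\cdot,t)$. On the unit disk define
\[
F_t(\zeta)=Q_t(\varphi_t(\zeta w))-2\varphi_t(\zeta w),\qquad L(\zeta)=-\log\big((1-|\zeta|)^2\|f(\zeta w)\|\big).
\]
Then $F_t$ is holomorphic with $\|F_t\|\le C$, and $L\ge0$ by \eqref{eq:growth}.

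(i) Write $\varphi_t(\zeta w)=\varrho v$ with $\varrho>0$ and $\|v\|=1$, and let $\delta=2-\Re\langle Q_t(v),v\rangle$. The Herglotz formula and Jensen's inequality give
\[
-\frac{\dot\varrho}\varrho\ge\frac{1-\varrho^2}{(1+\varrho)^2-\varrho\delta},\qquad\text{hence}\qquad\frac d{dt}\log\frac{e^t\varrho}{(1-\varrho)^2}\le-\frac{\varrho\delta}4 .
\]
Since $F_t=\varrho^2(Q_t(v)-2v)-2\varrho(1-\varrho)v$ and $\varrho(1-\varrho)\le-2\dot\varrho$, Lemma \ref{lem:rigid} yields $\|F_t\|^6\le C(\varrho\delta-\dot\varrho)$. Therefore, for every $s\ge0$,
\[
\log\|f(\zeta w)\|\le s-2\log(1-\|\varphi_s(\zeta w)\|)+C-c\int_s^\infty\|F_t(\zeta)\|^6dt .
\]

Let $I$ be a dyadic arc of length $2\pi2^{-k}$, $k\ge1$. Let $\zeta_0$ and $\zeta$ lie on radii through $I$, with $|\zeta|\ge|\zeta_0|=1-2^{-k}$. Take $s=\log(10\|f(\zeta_0w)\|)$. By \eqref{eq:growth}, $s\ge0$ and $\|\varphi_s(\zeta_0w)\|\le0.4$. The Schwarz--Pick inequality used in Lemma \ref{lem:julia} then gives $1-\|\varphi_s(\zeta w)\|\ge c\,2^k(1-|\zeta|)$. Thus
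\begin{equation}\label{eq:loss}
L(\zeta)\ge L(\zeta_0)-C_0+c\int_s^\infty\|F_t(\zeta)\|^6dt .
\end{equation}

(ii) Let $\zeta_I$ be the point of modulus $1-2^{-k}$ on the radius through the midpoint of $I$. We claim that there is an absolute $D$ such that every $I$ contains a dyadic arc $I'$ of length $2^{-D}|I|$ with
\[
L(\zeta_{I'})\ge L(\zeta_I)+C_0+1 .
\]
Suppose this fails for some $I$ and $D$. Put $s=\log(10\|f(\zeta_Iw)\|)$ and $r_j=1-2^{-k-j}$. Applying \eqref{eq:loss} to each $I'$, with $\zeta=\zeta_{I'}$, we get $L\le L(\zeta_I)+C$ on the whole arc $r_DI$. On this arc we therefore have
\begin{equation}\label{eq:bottom}
\int_s^\infty\|F_t\|^6dt\le C\qquad\text{and}\qquad\log\|f\|\ge s+2D\log2-C .
\end{equation}
For $D_0<D$, \eqref{eq:loss} gives $\log\|f\|\le s+2D_0\log2+C$ on $r_{D_0}I$.

Fix $\varrho_0\in(0,\frac12)$ such that $\|Q_t(z)\|\le\|z\|$ for $\|z\|\le\varrho_0$. By \eqref{eq:growth} there is an interval of times $t\ge s$, of length at least $D-2D_0-C$, for which $\|\varphi_t(\zeta w)\|$ is less than $\varrho_0$ on $r_{D_0}I$ and greater than $\varrho_0$ on $r_DI$. For such $t$, each radius through $I$ contains a point between these two arcs where $\|\varphi_t(\zeta w)\|=\varrho_0$, and hence $\|F_t\|\ge\varrho_0$.

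The subharmonic function $\|F_t\|$ is at most its Poisson integral over $|\zeta|=r_D$. For radii through the middle half of $I$, the complement of $r_DI$ contributes at most $C2^{-D_0}$ at the points just found. Fix $D_0$ so that this is below $\varrho_0/2$. The $L^6$ bound for the radial maximal function then gives $\int_I\|F_t(r_De^{i\theta})\|^6d\theta\ge c|I|$. Integrating in $t$ and using \eqref{eq:bottom}, we find $D\le C$. This proves the claim.

(iii) Mark one such $I'$ in every $I$. Given $r\ge\frac12$, let $j$ be maximal with $2^{-1-jD}\ge1-r$. Let $I_0\supset\dots\supset I_j$ be the dyadic arcs containing $e^{i\theta}$ with $k=1,1+D,\dots,1+jD$. Let $S(\theta)$ be the number of steps at which the next arc is the marked one. By (ii) and \eqref{eq:loss}, $L(re^{i\theta})\ge S(\theta)-C_0$. The variable $S$ is binomially distributed with parameters $j$ and $2^{-D}$. Hence
\[
(1-r)^2\int_0^{2\pi}\|f(re^{i\theta}w)\|\,d\theta\le C\big(1-2^{-D}(1-e^{-1})\big)^j\le C(1-r)^\eps
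\]
for an absolute $\eps>0$. For $r<\frac12$ this follows from \eqref{eq:growth}. Cauchy's formula with $r=1-1/m$ gives the bound for $P_m(w)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} J.~Agler and J.~E.~McCarthy, \emph{Pick Interpolation and Hilbert Function Spaces}, Amer. Math. Soc., 2002.

\bibitem{ATW} H.~Alexander, B.~A.~Taylor and D.~L.~Williams, The interpolating sets for $A^\infty$, \emph{J. Math. Anal. Appl.} 36 (1971), 556--566.

\bibitem{Br} F.~Bracci, Shearing process and an example of a bounded support function in $S^0(\B^2)$, \emph{Comput. Methods Funct. Theory} 15 (2015), 151--157.

\bibitem{BCD} F.~Bracci, M.~D.~Contreras and S.~D\'{\i}az-Madrigal, Pluripotential theory, semigroups and boundary behavior of infinitesimal generators in strongly convex domains, \emph{J. Eur. Math. Soc.} 12 (2010), 23--53.

\bibitem{BGHK} F.~Bracci, I.~Graham, H.~Hamada and G.~Kohr, Variation of Loewner chains, extreme and support points in the class $S^0$ in higher dimensions, \emph{Constr. Approx.} 43 (2016), 231--251.

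\bibitem{BR} F.~Bracci and O.~Roth, Support points and the Bieberbach conjecture in higher dimension, arXiv:1603.01532.

\bibitem{dB} L.~de Branges, A proof of the Bieberbach conjecture, \emph{Acta Math.} 154 (1985), 137--152.

\bibitem{CJ} L.~Carleson and P.~W.~Jones, On coefficient problems for univalent functions and conformal dimension, \emph{Duke Math. J.} 66 (1992), 169--206.

\bibitem{Dy} E.~M.~Dyn'kin, Free interpolation sets for H\"older classes, \emph{Mat. Sb.} 109 (1979), 107--128.

\bibitem{ERS} M.~Elin, S.~Reich and D.~Shoikhet, A Julia--Carath\'eodory theorem for hyperbolically monotone mappings in the Hilbert ball, \emph{Israel J. Math.} 164 (2008), 397--411.

\bibitem{Go} S.~Gong, \emph{The Bieberbach Conjecture}, Amer. Math. Soc. and International Press, 1999.

\bibitem{GHK} I.~Graham, H.~Hamada and G.~Kohr, Parametric representation of univalent mappings in several complex variables, \emph{Canad. J. Math.} 54 (2002), 324--351.

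\bibitem{GK} I.~Graham and G.~Kohr, \emph{Geometric Function Theory in One and Higher Dimensions}, Marcel Dekker, 2003.

\bibitem{Li} J.~E.~Littlewood, On inequalities in the theory of functions, \emph{Proc. London Math. Soc.} 23 (1925), 481--519.

\bibitem{Ro} O.~Roth, Pontryagin's maximum principle for the Loewner equation in higher dimensions, arXiv:1402.6896.

\bibitem{Ru} W.~Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.

\end{thebibliography}

\end{document}
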